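\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\bl}{\mathfrak{b}}
\newcommand{\Nf}{\mathcal{N}_f}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title[Common values of $\phi(n)$ and $\sigma(m)$]{An asymptotic formula for the number of common values of $\phi(n)$ and $\sigma(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, unconditionally, an asymptotic formula for the number of integers up to $x$ that are values both of Euler's function $\phi$ and of the sum-of-divisors function $\sigma$. In particular, the proportion of totients up to $x$ that are values of $\sigma$ has order $\log\log\log x/\log\log x$.
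\end{abstract}
\maketitle

\section{Introduction}

Write $V_\phi(x)$ and $V_\sigma(x)$ for the number of values of $\phi$, and of $\sigma$, in $[1,x]$. Erd\H{o}s \cite{erdos35} showed that $V_\phi(x)=x/(\log x)^{1+o(1)}$. After a series of refinements, notably by Maier and Pomerance \cite{MP88}, the order of magnitude was found by Ford \cite{ford98}. To state it, put
\[ a_i=(i+1)\log(i+1)-i\log i-1,\qquad g_0=1,\qquad g_j=\sum_{i=1}^j a_ig_{j-i}, \]
and let $\rho=0.542598\ldots$ be the positive root of $\sum_{i\ge1}a_i\rho^i=1$. Then $g_j=\gamma_0\rho^{-j}+O(1)$ for a constant $\gamma_0>0$ \cite[Lemma 3.7]{ford98}. With $k_0=\lfloor(\log_3x-\log_4x)/|\log\rho|\rfloor$, Theorems 1 and 14 of \cite{ford98} say that
\begin{equation}\label{eq:ford}
V_\phi(x)\asymp V_\sigma(x)\asymp\frac{x}{\log x}\,G,\qquad G:=\frac{(\log_2x)^{k_0}}{k_0!\,g_1\cdots g_{k_0}}=\exp\Big(\frac{(1+o(1))(\log_3x)^2}{2|\log\rho|}\Big).
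\end{equation}
This form of the estimate is recorded in \cite[\S3]{OAIv}, where it is sharpened to an asymptotic formula for $V_\phi(x)$.

Much less has been known about the number $V_{\phi,\sigma}(x)$ of common values in $[1,x]$. Ford, Luca, and Pomerance \cite{FLP10} settled a problem of Erd\H{o}s by showing that it tends to infinity, and Garaev \cite{Ga} improved their lower bound to $\exp((\log_2x)^C)$ for every fixed $C$. Ford and Pollack \cite{FPI} obtained $V_{\phi,\sigma}(x)=x/(\log x)^{1+o(1)}$ under a uniform prime $k$-tuples conjecture. In \cite{FPII} they proved unconditionally that $V_{\phi,\sigma}(x)\le V_\phi(x)/(\log_2x)^{1/2+o(1)}$. Here we remove the hypothesis from \cite{FPI} and determine $V_{\phi,\sigma}(x)$ asymptotically.

\begin{thm}\label{thm:main}
Write $V_\phi=V_\phi(x)$ and $V_\sigma=V_\sigma(x)$. As $x\to\infty$,
\[ V_{\phi,\sigma}(x)\sim\frac{\log_3x}{|\log\rho|\,\log_2x}\left(V_\phi\log\frac{V_\phi+V_\sigma}{V_\phi}+V_\sigma\log\frac{V_\phi+V_\sigma}{V_\sigma}\right). \]
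In particular, $V_{\phi,\sigma}(x)\asymp V_\phi(x)\log_3x/\log_2x$.
\end{thm}

The formula arises as follows. For $f=\phi,\sigma$ and $v\le x$, count the primes $p$ that occur as the largest prime factor of an $f$-preimage of $v$. The two counts behave like independent Poisson variables, whose means $\lambda_\phi$ and $\lambda_\sigma$ depend on the small prime factors of $v$. Almost all common values come from those $v$ for which the means have order $1$. For these, $\lambda_\phi/\lambda_\sigma$ is nearly constant and $\lambda=\lambda_\phi+\lambda_\sigma$ has density proportional to $\lambda^{-2}$. One is thus led to the integral
\begin{equation}\label{eq:integral}
\int_0^\infty(1-e^{-\alpha\lambda})(1-e^{-\beta\lambda})\frac{d\lambda}{\lambda^2}=\alpha\log\frac{\alpha+\beta}{\alpha}+\beta\log\frac{\alpha+\beta}{\beta}.
\end{equation}

Our treatment of preimages (Lemmas \ref{lem:regular} and \ref{lem:collide}) follows the methods of \cite{MP88} and \cite{ford98}. The prime $k$-tuples conjecture is replaced by a bilinear estimate, Lemma \ref{lem:bilinear}. Its proof rests on the determinant graph introduced by OpenAI \cite{OAIpd}, which has precedents in \cite{HR21,Pi}. The padding of the graph, the Diophantine conditions on its vertices, the division into arcs, and the comparison of high moments with a random model all come from \cite{OAIpd}. Related estimates for other shifts and for multiplicative weights appear in \cite{LWW,TPC}. We need arbitrary coefficients, which moreover depend on the small prime factors of the other variable, so we give a full proof in \S\ref{sec:bilinear}. It uses an Efron--Stein inequality in place of the memory expansion of \cite{OAIpd}.

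\subsection*{Notation}
We write $\log_k$ for the $k$-fold iterate of $\max\{1,\log\}$. The letters $p$ and $\ell$ denote primes, and $\delta$ denotes a small positive constant, not always the same. An integer is $z$-smooth if all its prime factors are at most $z$, and $z$-rough if they all exceed $z$. Its largest prime factor is $P^+(n)$, and $\Pi(z)=\prod_{p\le z}(1-1/p)$. For a summation variable, $n\sim N$ means $N<n\le2N$. Distances between measures are in total variation. Classical results used without a reference can be found in \cite{HR74,IK}.

\section{Proof of Theorem \ref{thm:main}}

From now on $f$ is $\phi$ or $\sigma$, and $\nu=\pm1$ is defined by $f(p)=p-\nu$. Put
\[ L=\log x,\qquad T=\log_2x,\qquad \eta=k_0/T,\qquad \ex{u}=\exp\exp u. \]
We call $u(n)=\log_2n$ the \emph{height} of $n$. If $p_1\ge p_2\ge\cdots$ are the prime factors of $n$, put $u_i(n)=u(p_i)$, with $u_i(n)=0$ for $i>\Omega(n)$. Define linear forms on finite sequences by
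\[ \Theta_1(\mathbf u)=\sum_{i\ge1}a_iu_i,\qquad \Theta_{j+1}(\mathbf u)=\Theta_j(\Theta_1(\mathbf u),\mathbf u). \]
An integer $n$ in the argument stands for the sequence $(u_i(n))$. By induction, the coefficient of $u_i$ in $\Theta_j$ is $\sum_{k=0}^{j-1}g_{j-1-k}a_{i+k}\asymp g_ja_i$, and
\begin{equation}\label{eq:theta}
\Theta_j(u,\mathbf u)=\Theta_{j+1}(\mathbf u)+g_j\,(u-\Theta_1(\mathbf u)).
\end{equation}
For each value of $f$, select the preimage whose list $p_1,p_2,\dots$ is lexicographically least. Let $\Nf$ be the set of selected preimages. This set is closed under removing the full power of the largest prime factor.

Given a large number $U$, the \emph{scale}, put $S=(\log U)^3$. An integer is \emph{normal up to $u$} if, for each interval $I\subset[0,u]$, the number of its prime factors with height in $I$, counted with multiplicity, is within $\sqrt{S|I|}+S$ of $|I|$. We call $n$ \emph{regular} if
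\begin{enumerate}
\item[(R1)] the squarefull part of $n$ is at most $e^S$;
\item[(R2)] $f(p)$ is normal up to $u(p)$ for each $p\mid n$;
\item[(R3)] $\sum_{i\ge1}a_iu_{j+i}(n)\le u_j(n)+U^{0.91}$ for each $j\ge1$.
\end{enumerate}
We call $n$ \emph{balanced} if $u_1(n)/\Theta_1(n)$ and $\Theta_1(n)/\Theta_2(n)$ are both within $10^{-4}$ of $\rho$. A \emph{tail} is an $n\in\Nf$ with $\Theta_2(n)\le T+T^{0.96}$. A tail is \emph{typical} if it is balanced, regular at scale $T$, and satisfies $0.9999T\le\Theta_2(n)\le T-T^{0.96}$. Let $H_f$ be the sum of $1/f(n)$ over the typical tails, and let $H=H_\phi+H_\sigma$.

Put $y=\ex{0.4T}$ and $Y=\ex{0.4T+\lfloor0.15T\rfloor}$. Let $m$ be a random $Y$-smooth integer, with $\PP(m)=\Pi(Y)/m$. Write $m=sr$, where $s$ is $y$-smooth and $r$ is $y$-rough; these factors are independent. Define
\[ \Sg(b)=\prod_{\ell\mid b}\frac{\ell}{\ell-1}\prod_{\ell\nmid b}\Big(1-\frac1{(\ell-1)^2}\Big), \]
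\[ A_f(s)=\Pi(y)\sum_{\substack{bcf(n)=s\\ n\text{ a typical tail}}}\Sg(b)\Sg(c),\qquad B(r)=\frac1{\Pi(y)}\sum_{\substack{d\mid r\\ P^+(d)>\ex{0.54T}}}\frac{\mu^2(d)}{\log d}, \]
and put $A=A_\phi+A_\sigma$ and $\lambda_f=A_fB/L$.

A \emph{model integer up to $z$} is a random $z$-smooth $b$ with probability proportional to $\Sg(b)/b$. Its exponents at different primes are independent, and $\ell^j\mid b$ has probability $1/\phi(\ell^j)$ for $\ell\le z$. Under the \emph{planted law} for $f$, the variables $b,c$ are model integers up to $y$, $n$ is a typical tail with probability proportional to $1/f(n)$, the three are independent, and $s=bcf(n)$. Then $\E A_f\sim H_f$, and the planted law of $s$ has density $A_f/\E A_f$ with respect to $\PP$.

The theorem follows from three lemmas.

\begin{lem}\label{lem:tails} As $x\to\infty$, the following hold.
\begin{enumerate}
\item $H_f\sim a_1\eta V_f(x)L/x$. The tails that are not typical have $\sum1/f(n)\ll T^{-\delta}H$.
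\item $\E|A_\phi/H_\phi-A_\sigma/H_\sigma|\to0$.
\item Fix a squarefree $q$ and units $e,e'$ modulo $q$. The planted laws of $(s,b\bmod q,c\bmod q)$ and $(s,eb\bmod q,e'c\bmod q)$ are at distance $o(1)$.
\item With planted probability $1-o(1)$, we have $|\log A_f(s)-\Theta_1(0.4T,n)|\le T^{0.94}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:B} We have $\PP(B>z)\ll1/z$ for all $z>0$. Moreover, $\PP(B>z)\sim1/(a_1z)$ uniformly for $0.141T\le a_1^{-1}\log z\le0.149T$.
\end{lem}

\begin{lem}\label{lem:poisson} We have $V_{\phi,\sigma}(x)=x\,\E\big[(1-e^{-\lambda_\phi})(1-e^{-\lambda_\sigma})\big]+o(xH/L)$.
\end{lem}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
By Lemma \ref{lem:B}, the expectation in Lemma \ref{lem:poisson}, conditioned on $s$, is $O(A(s)/L)$. So we may discard a set of $s$ contributing $o(H)$ to $\E A$. By Lemma \ref{lem:tails} and \eqref{eq:theta}, we may then assume that $A_f\sim(H_f/H)A$ and $0.142T\le a_1^{-1}\log(L/A)\le0.144T$. For such $s$, Lemma \ref{lem:B} and integration by parts show that the conditional expectation is asymptotic to $A/(a_1L)$ times \eqref{eq:integral}, with $\alpha=H_\phi/H$ and $\beta=H_\sigma/H$. Now average over $s$, use Lemma \ref{lem:tails}(i), and note that \eqref{eq:integral} is homogeneous of degree one.
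\end{proof}

\subsection{Technical preliminaries}
Let $\nu_1,\dots,\nu_k$ be signs and $\beta_1,\dots,\beta_k$ positive integers, with the $\nu_i\beta_i$ distinct. Extend the definition of $\Sg$ by
\[ \Sg(\beta_1,\dots,\beta_k)=\prod_\ell\Big(1-\frac1\ell\Big)^{-k}\,\frac{\#\{0<t<\ell:\ \ell\nmid\prod_i(t\beta_i+\nu_i)\}}{\ell-1}. \]
For $2\le z\le X$, the upper bound sieve gives
\begin{equation}\label{eq:sieve}
\#\{t\sim X:\ t\text{ is $z$-rough, all }t\beta_i+\nu_i\text{ are prime}\}\ll_k\Sg(\beta_1,\dots,\beta_k)\frac{X\Pi(z)}{(\log X)^k}.
\end{equation}
Let $\Delta(\beta_i,\beta_j)$ be the sum of $1/\ell$ over the primes that divide $\nu_i\beta_i-\nu_j\beta_j$ but not $\beta_i\beta_j$. Then
\begin{equation}\label{eq:ss}
\Sg(\beta_1,\dots,\beta_k)\ll_k\prod_i\Sg(\beta_i)\cdot\prod_{i<j}e^{O_k(\Delta(\beta_i,\beta_j))}\ll_k(\log_2\max\beta_i)^{O_k(1)}.
\end{equation}
We shall use the following remark.
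\begin{enumerate}
\item[($*$)] Suppose that a measure on pairs $\beta,\beta'\le x$ has mass $O(1)$, and that each prime $\ell\le L$ occurs in $\Delta(\beta,\beta')$ with measure $O(\ell^{-1/2})$. Then $\int e^{C\Delta}\ll_C1$ for each $C$.
\end{enumerate}
Indeed, the primes above $L$ contribute $O(1/T)$ to $\Delta$. Those in $(z,L]$ contribute more than $1$ only on a set of measure $O(z^{-1/2})$, and off this set $e^\Delta\ll\log z$.

Given $K$ and $Q$, the corresponding \emph{band} is the set of primes in $(Q,Q^2]\cup(Q^{100K},Q^{200K}]$. A \emph{block} is a product of $K$ distinct primes from the first interval and one prime from the second. Put $w=\exp(L^{0.05})$, and let $\Lambda_w$ be $1/\Pi(w)$ times the indicator of the $w$-rough integers. The next lemma is proved in \S\ref{sec:bilinear}.

\begin{lem}\label{lem:bilinear}
For each $C_1$ there is a $C_2$, and then for each $C_3$ there is a $K$, with the following property. Take a band with $L^{0.1}\le\log Q\le L^{0.42}$. Let $e(t)$ be the product of the primes in $(L^{C_2},Y]$ that divide $t$ and lie outside the band. If $x^{1/3}\le X\le x$, if $d\le L^{C_3}$ is $L^{C_2}$-smooth, and if $F$ and $\gamma$ are any functions bounded by $1$, then uniformly in $Z$,
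\[ \sum_{\substack{\bl\sim Z\\ \bl\text{ a block}}}\ \sum_{\substack{t\sim X/Z\\ d\mid t}}F(t)\gamma(\bl,e(t))\,(\Lambda-\Lambda_w)(t\bl+\nu)\ll\frac{X}{dL^{C_1}}. \]
\end{lem}

\begin{lem}\label{lem:regular}
The values $v\le\ex U$ of $f$ having a preimage that is not regular at scale $U$ satisfy $\sum1/v\ll e^{-\delta S}$. If $U=T$, their number is $O(xe^{-\delta S}/L)$.
\end{lem}

\begin{proof}
By \eqref{eq:ford}, the sum of $1/v$ over all values $v\le\ex U$ is $\exp(O(\log^2U))$. So we may exclude a property of a unitary divisor $n^*$ of the preimage whenever the corresponding values $f(n^*)$ have reciprocal sum $O(e^{-\delta S})$. This disposes of (R1). It also disposes of (R2). Indeed, sieving on $P^+(f(p))$ and applying Rankin's method to the cofactor, as in \cite[Lemma 2.6]{ford98}, shows that (R2) fails for only $O(Xe^{-\delta S}/\log X)$ primes $p\le X\le2\ex U$.

For (R3), let $U+1\ge h_0\ge\dots\ge h_{k-1}\ge S$ be integers, with $k\le U^{0.1}$, and put $h_k=S$. Consider the $\ex{h_0+2}$-smooth integers $v$ divisible by a product $b_0\cdots b_{k-1}$ in which $b_i$ is normal up to $h_i$. Such a $v$ has at least $i(h_{i-1}-h_i-2\sqrt{SU})$ prime factors with height in $(h_i,h_{i-1}]$. Rankin's method, with weight $i$ on these primes, gives
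\begin{equation}\label{eq:rankin}
\log\sum\frac1v\le\sum_{i=1}^k(i-i\log i)(h_{i-1}-h_i)+U^{0.75}\le h_0-\sum_{i=1}^{k-1}a_ih_i+U^{0.8}.
\end{equation}

Now let $n$ satisfy (R1) and (R2), and let $n^*$ be its part composed of primes of height at most $U^{0.9}$. By Rankin's method we may assume that $\Omega(f(n^*))\le10U^{0.9}$. By (R2), the heights of the primes in $n^*$ then have sum $O(SU^{0.9})$. Suppose that $p_j,\dots,p_{j+k-1}$ have height above $U^{0.9}$, where $k\le U^{0.1}$. Apply \eqref{eq:rankin} to $f(p_jp_{j+1}\cdots)$, and sum over the at most $\exp(U^{0.2})$ choices for the integer parts of these heights. We find that we may assume
\[ \sum_{1\le i<k}a_iu_{j+i}(n)\le u_j(n)+U^{0.85}. \]
This is impossible for $k=\lfloor U^{0.1}\rfloor$, because $a_i\to\infty$. Hence we can include all the primes of height above $U^{0.9}$, and (R3) follows.

For the second statement, discard the $O(x/L^2)$ integers with $v\le\sqrt x$ or $\Omega(v)>10T$, and use \eqref{eq:ford} directly for (R1). Both $v$ and its preimage now have a prime factor above $x^{1/(21T)}$. Count that prime (of $v$ when $j=1$ in the last step, and of the preimage otherwise) instead of summing its reciprocal. This multiplies each bound by $T^{O(1)}x/L$.
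\end{proof}

Since $a_1+a_2>1$, condition (R3) shows that a regular $n$ with $u_1(n)\ll U$ has $O(\log U)$ prime factors of height above $U^{0.92}$. We call these \emph{large}. The heights of the other prime factors have sum $O(U^{0.92})$.

\begin{lem}\label{lem:collide} At scale $U$, the following hold.
\begin{enumerate}
\item Let $j\in\{1,2\}$ and $u\le U$. Put $I_1(n)=\Theta_1(n)$ and $I_2(n)=u+\Theta_1(u,n)$. Then
\[ \sum e^{-I_j(n)}/v\le\exp(ju+U^{0.93}), \]
where the sum is over solutions of $v=b_1\cdots b_jf(n)=b_1'\cdots b_j'f(n')$ in which $v$ is $\ex u$-smooth, each $b_i$ is normal up to $u$, and $n,n'\in\Nf$ are regular.
\item Consider the pairs $(p,n)$ with $n\in\Nf$, $pn\notin\Nf$, $f(pn)\le\ex U$, and
\[ u(p)\ge\max\{\Theta_1(n),u_1(n)\}+U^{0.95}. \]
They satisfy $\sum1/f(pn)\ll e^{-\delta S}$. If $U=T$, then $O(xe^{-\delta S}/L)$ of them have $p>\sqrt x$.
\end{enumerate}
\end{lem}

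\begin{proof}
(i) Cancel the large primes common to $n$ and $n'$; summing over these costs a factor $\exp(O(\log^2U))$. Let $k(h)$ and $k'(h)$ count the remaining large primes of $n$ and $n'$ with height above $h$. As $(k+j)\log(k+j)-k$ increases with $k$, we have
\[ I_j(n)\ge\int_0^u\big((k+j)\log(k+j)-k\big)\,dh. \]
Fix the integer parts of the heights of these primes. Each side of the equation is a product of $O(\log U)$ factors: the $b_i$, the numbers $f(p)$ with $p$ large, and the value of $f$ on the rest of the preimage. These factors determine the solution, since $f$ is injective on $\Nf$. Write them as the row and column products of a matrix of positive integers.

Mark the largest prime factor of each $f(p)$. By (R2), it has height at least $u(p)-3S$. Solutions in which the square of a marked prime divides $v$ are negligible. Fix the cells containing the marked primes, their order, and everything unmarked. Sum the reciprocals of the marked primes, starting with the largest. Each is the variable in one or two distinct linear forms taking prime values, and it occurs in none of the primality conditions still to be used. By \eqref{eq:sieve}, the sum is at most $\exp(-\int_0^u(k+k')\,dh+O(S\log U))$.

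On an interval $I\subset[U^{0.92}+1,u]$ where $k$ and $k'$ are constant, an unmarked prime has $(k+j)(k'+j)$ possible cells. There are at most $(k+j)(|I|+2\sqrt{SU})$ such primes. Rankin's method, with weight $1/(k'+j)$, bounds their contribution by
\[ \exp\big((k+j)(1+\log(k'+j))|I|+U^{0.6}\big). \]
The primes of smaller height, and those within $2$ of a jump of $k$ or $k'$, contribute $\exp(O(U^{0.92}\log^2U))$. Since $(k+j)\log(k'+j)-k'$ is largest when $k'=k$, we obtain (i).

(ii) By Lemma \ref{lem:regular} and its proof, we may assume that $n$ is regular and $f(p)$ is normal. Call two pairs $(p,n)$ and $(p',n')$ a \emph{collision} if $f(pn)=f(p'n')$, $p\ne p'$, $p'>P^+(n')$, $f(p')$ is normal, and $n'\in\Nf$ is regular. If all preimages of $f(pn)$ are regular, then its selected preimage gives a collision. Among the pairs that map to an exceptional value of Lemma \ref{lem:regular}, all but at most one are in a collision. So it is enough to count collisions.

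Put $u=\lceil u_1(n)+100S\rceil$. Comparing the numbers of prime factors on the two sides shows that $f(n')$ is $\ex u$-smooth. Hence $f(p)=tb$ and $f(p')=tb'$, where $t$ is $\ex u$-rough, $b\ne b'$ are $\ex u$-smooth, and $bf(n)=b'f(n')$. By \eqref{eq:sieve}, the sum of $1/t$ is at most $\exp(-u-\Theta_1(n)-U^{0.95}/2)$. For the second statement, the number of $t$ is at most $x/(Lbf(n))$ times the same quantity. Now apply (i) with $j=1$, and sum over $u$.
\end{proof}

The next lemma says that, after multiplication by a model integer, a shifted prime is indistinguishable from its local model. For a squarefree $q$, put
\[ \psi(n)=\prod_{\ell\mid q,\ \ell\nmid2n}\frac{\ell-1}{\ell-2}\,\one_{\ell\nmid n+\nu}. \]
For every $n$, the mean of $\psi(en)$ over the units $e$ modulo $q$ is $1$.

\begin{lem}\label{lem:noise}
Fix a squarefree $q$ and residue classes $b_0,n_0$ modulo $q$. Let $U=u(X)$ and $0.725U\le u(z)\le0.9U$. With $D(t,c)=\one_{tc+\nu\text{ prime}}\log t-\Sg(c)\psi(tc)$, we have
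\[ \sum_{\substack{t\sim X\\ t\ z\text{-rough}}}\ \sum_{s\ z\text{-smooth}}\frac1{ts}\,\Bigg|\sum_{\substack{bc=s\\ b\equiv b_0,\ tc\equiv n_0}}\Sg(b)D(t,c)\Bigg|\ll_qe^{-\delta U}\log z. \]
\end{lem}

\begin{proof}
We use Lemma \ref{lem:bilinear} with $x=X^2$, $d=1$, and a large absolute constant $C_1$. Choose $\gg U$ disjoint bands in the permitted range. Call $s$ good if $\omega(s)\ge1.445U$, if $\Omega(s)\le3U$, and if for at least $\delta U$ of the bands the part of $s$ in the band is a block. A product of two model integers up to $z$ is good with probability $1-O(e^{-\delta U})$. By \eqref{eq:sieve}, $\sum_t|D(t,c)|/t\ll\Sg(c)/\log z$. So we may restrict to good $s$, and then replace the first term of $D$ by $\Lambda(tc+\nu)$.

Apply Cauchy's inequality with weight $\tau(s)$. As $\sum\tau(s)/(ts)\ll\log z$, it suffices to prove that
\[ \sum_{t}\sum_{s\text{ good}}\frac1{ts\tau(s)}\sum_{bc=b'c'=s}\Sg(b)\Sg(b')D(t,c)D(t,c')\ll e^{-\delta U}\log z, \]
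with the congruences understood. The terms with $c=c'$ contribute at most $U^{O(1)}e^U2^{-1.445U}\log z$, and $1.445\log2>1$. For all but a proportion $e^{-\delta U}$ of the pairs $(c,c')$, one of the blocks of $s$ divides $c$ and is coprime to $c'$. The exceptional pairs with $c\ne c'$ are acceptable by \eqref{eq:sieve}.

For the other pairs, let $\bl$ be the first such block, and write $c=\bl c_0$. Fix its band and its class modulo $q$. Replacing $\bl$ by another block preserves all conditions of summation, and changes $\Sg(b')$ by a factor $1+O(1/Q)$. We are left with sums $\sum F(tc_0)D(t,\bl c_0)/(tc_0\bl)$, in which $F\ll(\log X)^{O(1)}$ does not depend on $\bl$. After a dyadic subdivision, Lemma \ref{lem:bilinear} allows us to replace $\Lambda$ by $\Lambda_w$. Now sum over the largest prime of $\bl$. By the fundamental lemma and the Bombieri--Vinogradov theorem, $\Lambda_w(tc+\nu)$ has mean $\Sg(c)\psi(tc)$, up to an error smaller than any power of $\log X$. This cancels the second term of $D$.
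\end{proof}

Summing over dyadic ranges gives the following consequence.
\begin{enumerate}
\item[($**$)] Choose $p$ with $U-1<u(p)\le U$, with probability proportional to $1/f(p)$. Let $b,c$ be model integers up to $\ex{0.8U}$. Choose an $\ex{0.8U}$-rough $t$ with $U-1<u(t)\le U$, with probability proportional to $1/(t\log t)$. If the choices are independent, then the laws of $f(p)b$ and $tcb$ are at distance $O(e^{-\delta U})$. The same holds, with $b\bmod q$ also recorded, if we condition on $q\mid f(p)$ and on $q\mid c$ respectively.
\end{enumerate}
Note that the law of $tcb$ does not depend on $f$.

\subsection{Proof of Lemma \ref{lem:tails}}
For $1\le j\le k_0$, put $\eta_j=\eta g_j\asymp\rho^{k_0-j}$, and define a measure on $\Nf$ by
\[ \mu_j(n)=\eta_j\eta_{j+1}\cdots\eta_{k_0}\,e^{-\eta\Theta_j(n)}/f(n). \]
We have $\eta\Theta_j(n)\gg\eta_j\sum_iu_i(n)$. So by \eqref{eq:ford}, if $k_0-j$ is bounded, then $\mu_j$ has bounded mass and is tight, uniformly in $x$. For general $j$ we use the scale $U=\eta_j^{-1.01}$. By \eqref{eq:ford} and Lemma \ref{lem:regular}, the $n$ that are irregular or have $f(n)>\ex U$ carry $\mu_j$-mass $O(\eta_j)$.

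\emph{A recursion.} Regard $\mu_j$ as a measure on sequences of primes. Let $\mathcal E_j$ be the operation that prefixes to $n$ a prime $p$ with $\xi:=u(p)-\Theta_1(n)\ge0$, with weight $\eta_je^{-\eta_j\xi}/f(p)$. These weights have sum $1+O(\eta_j)$. Write a regular element of $\Nf$ as $p^kn$ with $p>P^+(n)$, so that $n\in\Nf$. If $k=1$ and $\xi\ge0$, then $\mu_j$ and $\mathcal E_j\mu_{j+1}$ agree there, by \eqref{eq:theta}. By (R3), the other cases have $\mu_j$-mass $O(\eta_jU^{0.91}\|\mu_{j+1}\|)$. By downward induction, $\|\mu_j\|\ll1$, and $\mu_j\le\mathcal E_j\mu_{j+1}$ apart from mass $O(\eta_j^\delta)$.

There is a convenient continuous version of $\mathcal E_j\cdots\mathcal E_{k-1}$. Starting from $n$, define for $i=k-1,\dots,j$ the real numbers
\[ U_i=\Theta_1(U_{i+1},\dots,U_{k-1},n)+E_i/\eta_i, \]
where the $E_i$ are independent exponential variables of mean $1$. Given these, choose primes $p_i$ independently as in ($**$), with $U=U_i$ (arbitrarily if $U_i<2$). Call this operation $\mathcal I_{j,k}$. By Mertens' theorem, its $i$th step differs from $\mathcal E_i$ by $O(\eta_i(k-i)^2)$. So $\mathcal I_{j,k}$ differs from $\mathcal E_j\cdots\mathcal E_{k-1}$ by $O(\eta_k)$. From \eqref{eq:theta},
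\begin{equation}\label{eq:chain}
U_i=\Theta_{k-i}(n)+\sum_{l=i}^{k-1}\frac{g_{l-i}E_l}{\eta_l},\qquad \eta\Theta_j(U_j,\dots,U_{k-1},n)=\eta\Theta_k(n)+\sum_{l=j}^{k-1}E_l.
\end{equation}
The ratio of corresponding coefficients of $\Theta_l$ and $\Theta_{l+1}$ tends uniformly to $\rho$. So by \eqref{eq:chain} and Chernoff's bound, the output is balanced with probability $1-O(e^{-\delta(k-j)})$, for any starting point. Taking $k$ midway between $j$ and $k_0$, we see that the unbalanced $n$ have $\mu_j$-mass $O(\eta_j^\delta)$.

If $n\in\Nf$ is balanced, then $u_1(n)\le\Theta_1(n)$, and Lemma \ref{lem:collide}(ii) applies to its extensions with $\xi\ge U^{0.95}$. This gives the reverse inequality between $\mu_j$ and $\mathcal E_j\mu_{j+1}$. Hence
\begin{equation}\label{eq:rec}
\|\mu_j-\mathcal I_{j,k}\mu_k\|\ll\eta_k^\delta\qquad(1\le j\le k\le k_0).
\end{equation}

\emph{Proof of} (i). Let $j\in\{1,2\}$, and put $W=e^{\eta\Theta_j-k_0}\one_{\Theta_j\le T}$. On the set $\Theta_j\le T$, the weight $1/f(n)$ equals $e^{k_0}(\eta_j\cdots\eta_{k_0})^{-1}W\mu_j$. Put $k_1=\lfloor k_0/2\rfloor$. By \eqref{eq:chain}, the mean of $W$ under $\mathcal I_{j,k_1}$ is $O(k_0^{-1/2})$, for any starting point. Here we may evaluate $W$ at the $U_i$ rather than at the primes, since this changes $\eta\Theta_j$ by only $T^{-1+o(1)}$. Fix $M$ and put $k=k_0-M$. Applying \eqref{eq:rec} from $j$ to $k_1$ and from $k_1$ to $k$, we get, for large $x$,
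\begin{equation}\label{eq:weighted}
\int W\,d|\mu_j-\mathcal I_{j,k}\mu_k|\ll\rho^{\delta M}k_0^{-1/2}.
\end{equation}
For a bounded starting point, \eqref{eq:chain} and Stirling's formula show that the mean of $W$ under $\mathcal I_{j,k}$ is asymptotic to $(2\pi k_0)^{-1/2}$. Letting $M\to\infty$ slowly, we obtain
\begin{equation}\label{eq:masses}
\sum_{\substack{n\in\Nf\\ \Theta_1(n)\le T}}\frac1{f(n)}=(\|\mu_1\|+o(1))G,\qquad \sum_{\substack{n\in\Nf\\ \Theta_2(n)\le T}}\frac1{f(n)}=(\|\mu_1\|+o(1))a_1\eta G.
\end{equation}
Relative to $G$ and $\eta G$ respectively, each of the following has mass $O(T^{-\delta})$: the irregular or unbalanced $n$ in these sums; the $n$ with $\Theta_j<0.9999T$, for which $W\le e^{-k_0/10^4}$; and the $n$ with $|\Theta_j-T|\le T^{0.96}$, by \eqref{eq:chain} and \eqref{eq:rec}.

By Lemma \ref{lem:regular}, all but $O(x/L)$ values $v\le x$ have a regular selected preimage $pn$, with $\Theta_1(n)\le T+T^{0.96}$ and $\log p\gg L/\log T$. The $n$ just listed therefore give $o(xG/L)$ values. For the others, $f(n)=x^{o(1)}$, and there are $(1+o(1))x/(Lf(n))$ choices for $p$. By Lemma \ref{lem:collide}(ii), all but $o(xG/L)$ of these pairs give distinct values. Thus $V_f(x)=(\|\mu_1\|+o(1))xG/L$. Now \eqref{eq:ford} gives $\|\mu_1\|\gg1$, and (i) follows from \eqref{eq:masses}.

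\emph{Proof of} (ii). By \eqref{eq:weighted}, we may replace the planted law of $n$ by the law of $\mathcal I_{2,k}$, started at a bounded integer and weighted by $W$. We must show that the resulting law of $s$ is asymptotically independent of $f$ and of the starting point.

Couple the variables $U_i$ of two such chains in three stages. In the first $M_1$ steps, arrange that $\Theta_{k-M_1}$ takes the same value on both sequences. By \eqref{eq:chain}, this means coupling a gamma variable with a bounded translate, so it fails with probability $O(M_1^{-1/2})$. We may then assume that the difference $\mathbf d$ of the two sequences is bounded. The estimate for $g_j$ gives $\Theta_l(\mathbf d)=\theta\rho^{-l}+O(l^2)$ for some $\theta=\theta(\mathbf d)$. As $\Theta_{k-M_1}(\mathbf d)=0$, it follows that $\Theta_l(\mathbf d)\ll l^2$ for $l\le k-M_1$.

In the next $M_2$ steps, use the same $E_i$ in both chains. The successive differences of the $U_i$ are the numbers $\Theta_l(\mathbf d)$. From then on, force the $U_i$ to agree. This requires translating $E_i$ by $O(\eta_i(k-i)^4)$, so it fails with total probability $O(\rho^{M_2}M_2^4)$. Failures with $i<k_1$ have probability $O(T^{-\delta})$, and after an earlier failure the mean of $W$ is still $O(k_0^{-1/2})$. When the coupling succeeds, the two values of $\eta\Theta_2$ differ by $T^{-1+o(1)}$. So the weighted laws of $(U_i)_{2\le i<k'}$, where $k'=k-M_1-M_2$, can be made arbitrarily close.

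With probability near $1$, we have $\eta_i^{-1/2}\le U_i\le0.3T$ for $2\le i<k'$. Condition on the $U_i$. Apply ($**$) once for each such $i$, using the $\ex{0.8U_i}$-smooth part of $b$. At a total cost $O(\sum e^{-\delta U_i})$, this replaces $s$ by
\[ s_0\,bc\prod_{2\le i<k'}t_ic_i, \]
where $s_0$ comes from the starting point and the first $M_1+M_2$ steps. Only $s_0$ still depends on the chain, and it is bounded in probability. For each fixed prime, its exponents in $c_2,\dots,c_{k_1}$ are independent and identically distributed, with span $1$. The law of their sum is therefore asymptotically invariant under bounded translations. So deleting $s_0$ changes the law by $o(1)$, and (ii) follows.

\emph{Proof of} (iii). Use the same description of $n$. With probability near $1$, there is a bounded $i$ with $q\mid f(p_i)$. Condition on the least such $i$, and apply the last part of ($**$) to it. This replaces $f(p_i)$ by $t_ic_i$ and preserves the joint law of $(s,b\bmod q,c\bmod q)$, up to $o(1)$. Consider the prime factors of $bcc_i$ with height in $[\sqrt T,2\sqrt T]$. With probability $1-o(1)$ they are distinct, and their number in each reduced class modulo $q$ tends to infinity. Given these primes, each lies in $b$, $c$, or $c_i$ with equal probability, independently of everything else. So their contributions to $b$ and $c$ are asymptotically independent uniform units modulo $q$. This proves (iii).

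\emph{Proof of} (iv). We may assume that $b$ and $c$ are normal up to $u=0.4T$, at scale $T$. The upper bound follows from Lemma \ref{lem:collide}(i) with $j=2$ and Markov's inequality. For the lower bound, fix the integer parts of the heights of the large primes of $n$. By \eqref{eq:rankin}, the possible $s$ form a set of $\PP$-measure at most $\exp(-\Theta_1(u,n)+T^{0.93})$. The planted law has density $A_f/\E A_f$, so the part of this set where the lower bound fails has planted probability $O(\exp(-T^{0.93}))$. Now sum over the $T^{O(\log T)}$ choices of heights. \qed

\subsection{Proof of Lemma \ref{lem:B}}
For later use we begin more generally. From now on $S=(\log T)^3$. Let $S\le U<U^+\le T-S$, with $U^+-U$ an integer, and define $m=sr$ as before with $\ex U$ and $\ex{U^+}$ in place of $y$ and $Y$. For $0\le j\le U^+-U$, let $N_j$ be the number of distinct primes of height at most $U+j$ dividing $r$. Put
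\[ Z_j=2^{N_j}e^{-j},\qquad Z^*=\max_jZ_j,\qquad Z^+=\sum_jZ_j. \]
The increments of $N_j$ are independent, and $\E Z_j^\theta\asymp\exp(j(2^\theta-1-\theta))$ for $0\le\theta\le2$. We claim that
\begin{equation}\label{eq:walk}
\PP(Z^*>z)\ll1/z,\qquad \E\big[(Z^+)^2\one_{Z^*\le z}\big]\ll z.
\end{equation}
The first bound is Doob's inequality for the martingale $Z_j/\E Z_j$. For the second, let $i\le j$. Since $\sqrt2<3/2$,
\[ \E[Z_iZ_j\one_{Z^*\le z}]\le z^{1/2}\E[Z_iZ_j^{1/2}\one_{Z_i\le z}]\ll ze^{-\delta(j-i)}\,\E[Z_i(Z_i/z)^{1/2}\one_{Z_i\le z}]. \]
After tilting by the martingale, $\log Z_i$ is a random walk with drift $a_1+o(1)>0$ and exponential tails. Its expected number of visits to any unit interval is $O(1)$, and this gives the second bound.

Next, for fixed $\eps>0$ and $z\to\infty$,
\begin{equation}\label{eq:far}
\PP\Big(\sum_{|a_1j-\log z|>(\log z)^{0.9}}Z_j>\eps z\Big)=o(1/z).
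\end{equation}
To see this, take moments of order $1+\kappa$ for the small $j$ and $1-\kappa$ for the large $j$, where $\kappa=(\log z)^{-1/2}$, and use $\E Z_j^{1\pm\kappa}\asymp\exp(j(\pm a_1\kappa+O(\kappa^2)))$.

Return to the cutoffs $y$ and $Y$. Since $B\ll Z^+$, the first assertion of the lemma follows from \eqref{eq:walk}. By Mertens' theorem, the numbers $u(\ell)-0.4T$ with $\ell\mid r$ can be coupled with a Poisson process of rate $1$. The coupling fails with probability $O(1/y)$, and it moves points by $o(1)$. For such a process on $(0,\infty)$, let
\[ \mathcal B=\sum_I\Big(\sum_{u\in I}e^u\Big)^{-1}, \]
where $I$ runs over the finite nonempty sets of points. The bound \eqref{eq:far} holds for this process too, so the restrictions on $P^+(d)$ in $B$ are immaterial. As $\Pi(y)\sim e^{-\gamma}/\log y$, with $\gamma$ Euler's constant, it remains to show that $\PP(\mathcal B>z)\sim e^{-\gamma}/(a_1z)$.

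We use Goldie's implicit renewal theorem \cite[Theorem 2.3 and Lemma 9.4]{Go}. Suppose that $M>0$, $\log M$ is nonarithmetic, $\E M=1$, and $0<\E[M\log M]<\infty$. Suppose that $\mathcal B'$ is independent of $M$, has the law of $\mathcal B\ge0$, and $\E|\mathcal B-M\mathcal B'|<\infty$. Then $z\PP(\mathcal B>z)\to\E[\mathcal B-M\mathcal B']/\E[M\log M]$.

Let $u_0$ be the first point of the process. Take $M=2e^{-u_0}$, and form $\mathcal B'$ from the other points, translated by $-u_0$. Then $\E M=1$ and $\E[M\log M]=a_1/2$. Also
\[ \mathcal B-M\mathcal B'=e^{-u_0}\Big(1-\sum_t\Big(\frac1t-\frac1{t+1}\Big)\Big), \]
where $t$ runs over the sums $\sum_{u\in I}e^u$ occurring in $\mathcal B'$. The points $e^u$ have intensity $dt/t$ on $(1,\infty)$, so these sums have intensity $\omega(t)\,dt$, where $\omega$ is Buchstab's function. Using $(t\omega(t))'=\omega(t-1)$ and $\omega(\infty)=e^{-\gamma}$, we get
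\[ \int_1^\infty\omega(t)\Big(\frac1t-\frac1{t+1}\Big)dt=\int_1^2\frac{dt}{t^2}+\omega(2)-e^{-\gamma}=1-e^{-\gamma}. \]
Hence $\E[\mathcal B-M\mathcal B']=e^{-\gamma}/2$, as required. \qed

\subsection{Proof of Lemma \ref{lem:poisson}}
Throughout, we discard the integers having more than $10T$ prime factors or divisible by the square of a prime above $\ex S$. Their density, among the $v\le x$ and under $\PP$, is $O(L^{-2})$.

\emph{Pairs of representations.} Take general cutoffs $U,U^+$ as above, and any family of tails for $\phi$ and $\sigma$ with $f(n)$ being $\ex U$-smooth. Define $A(s)$ as before from this family, with $\ex U$ in place of $y$. A \emph{representation} of $m=sr$ is a quadruple $(b,c,n,d)$, with $n$ in the family, such that
\[ s=bcf(n),\qquad 1<d\mid r,\qquad cd+\nu\text{ is prime}. \]
Its \emph{weight} is $\Sg(b)$, and its \emph{multiplier} is $\beta=br/d$. Note that $\Sg(\beta)\sim\Sg(b)$. Let $A'(s)$ be the part of $A(s)$ coming from some subset of the triples $(b,c,n)$. We claim that
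\begin{equation}\label{eq:pairs}
\E\Big[\one_{AZ^*\le z}\sum\Sg(b)\Sg(b')\Big]\ll z\,\E A',
\end{equation}
where the sum is over pairs of representations with $d\ne d'$, the first having its triple in the subset. We also claim that the bound gains a factor $\ell^{-1/2}$ if a given prime $\ell\le L$ is required to occur in $\Delta(\beta,\beta')$. By ($*$), we may then insert $e^{C\Delta(\beta,\beta')}$ in \eqref{eq:pairs}.

Condition on $s$ and on all the $N_j$; this fixes $AZ^*$. For an upper bound, we may treat the primes $r_i$ of $r$ as independent, each with its height in a given unit interval. Fix the two triples and the sets $I\ne I'$ of indices that make up $d$ and $d'$. Let $h$ and $h'$ be the right endpoints of the highest intervals used by $I$ and $I'$. By \eqref{eq:walk}, it suffices to show that both primality conditions hold with probability $O(\Sg(c)\Sg(c')e^{-h-h'})$, with the stated gain for $\ell$.

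Choose $i\in I\cup I'$ in the highest interval. If $i\in I\cap I'$, apply \eqref{eq:sieve} to $r_i$. This gives the required bound multiplied by $\exp(O(\Delta(cd/r_i,c'd'/r_i)))$. Now average over one prime whose index lies in exactly one of $I,I'$. By the Brun--Titchmarsh inequality, a prime $\ell\le L$ occurs in this $\Delta$, or in $\Delta(\beta,\beta')$, with probability $O(1/\ell)$. We finish by ($*$) and Cauchy's inequality. If instead $i\in I\setminus I'$, say, sieve first on $r_i$ and then on a highest prime of $d'$. The condition at $\ell$ confines $r_i$ to one class modulo $\ell$, which gains $1/\ell$. This proves both claims.

Let $H^*$ be the sum of $1/f(n)$ over the family, and $H'$ the sum over a subfamily. Write $v\le x$ as $v=mt$, with $t$ being $\ex{U^+}$-rough. By the sieve and \eqref{eq:walk},
\begin{equation}\label{eq:big}
\#\{v\le x:\ AZ^*>z\}\ll xH^*/z.
\end{equation}
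Say that $v$ is \emph{doubly represented} if $m$ has a representation for each of $\phi$ and $\sigma$ with $\omega(d)\ge S$ and $t\beta+\nu$ prime, and at least one of the two tails lies in the subfamily. By \eqref{eq:sieve}, \eqref{eq:ss}, and \eqref{eq:pairs},
\begin{equation}\label{eq:small}
\#\{v\le x:\ AZ^*\le z,\ v\text{ is doubly represented}\}\ll xzH'/L^2.
\end{equation}
Here we have also included the pairs with $d=d'$. For these the singular series lose at most $T^{O(1)}$, while the pairs $I=I'$ form a proportion $O(2^{-S})$ of the pairs with the same $h$ and $h'$.

\emph{Reduction to typical tails.} Let $v\le x$ be a common value, with selected preimages $p_0p_1n$ and $p_0'p_1'n'$, where the two largest primes are displayed. We may discard $o(xH/L)$ values. So we may assume that both preimages are regular at scale $T$, that $v>\sqrt x$, and that $u(p_1),u(p_1')>S$; by \eqref{eq:ford}, the last condition excludes at most $(x/L)\exp(O(\log^2S))$ values. By (R3) and \eqref{eq:theta}, $n$ and $n'$ are tails, and if $n$ is typical then
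\begin{equation}\label{eq:p1}
0.542T\le u(p_1)\le0.544T.
\end{equation}

Put $S'=100S$. If $u(p_1)>T-10S'$ or $u(p_1)<u_1(n)+10S'$, then $n$ is not typical. Since $\log p_0\gg L/\log T$, Lemma \ref{lem:tails}(i) shows that there are $O(S'T^{-\delta}(\log T)xH/L)$ such $v$. We discard these, and do the same for $p_1'$.

Now $|u_1(n)-u_1(n')|\le S'$. Otherwise, by (R2), there would be an interval of heights of length $90S$ in which $v$ has at least $238S$ and at most $201S$ prime factors. So there is a multiple $U$ of $S'$ such that $u_1(n),u_1(n')\in[U-3S',U-S']$. Take the family of all tails with this property, the subfamily of those that are not typical, and $U^+$ as large as possible. If $n$ or $n'$ is not typical, then $v$ is doubly represented. Optimizing $z$ in \eqref{eq:big} and \eqref{eq:small}, we find $O((x/L)\sqrt{H^*H'})$ such $v$. By Cauchy's inequality and Lemma \ref{lem:tails}(i), the sum of these bounds over $U$ is $o(xH/L)$.

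We may therefore assume that both tails are typical. Return to the cutoffs $y,Y$ and the family of typical tails. By \eqref{eq:p1}, we need only representations with $P^+(d)>\ex{0.54T}$, and from now on we impose this condition. Fix $\eps>0$. By \eqref{eq:big} and \eqref{eq:small}, all but $O(\eps xH/L)$ common values satisfy
\begin{equation}\label{eq:window}
\eps L<AZ^*\le L/\eps.
\end{equation}
By \eqref{eq:walk}, the $m$ violating \eqref{eq:window} also contribute only $O(\eps H/L)$ to the expectation in the lemma.

Let $\QQ$ be the restriction of $(L/H)\PP$ to \eqref{eq:window}. It has mass $O(1/\eps)$, and $\QQ(\lambda_f>z)\ll1/z$. ``Almost all $m$'' will mean all outside a set of $\QQ$-measure $o(1)$. By \eqref{eq:walk}, a set of $s$ contributing $o(H)$ to $\E A$ has $\QQ$-measure $o(1)$.

\emph{The representations of almost all $m$.} Fix a squarefree $q$. For given $n$, $d$, and $b_0\bmod q$, compare the total weight of the representations with $b\equiv b_0$ to
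\begin{equation}\label{eq:model}
\frac1{\log d}\sum_{bcf(n)=s,\ b\equiv b_0}\Sg(b)\Sg(c)\psi(cd).
\end{equation}
Apply Lemma \ref{lem:noise} with $t=d$ and $z=y$, noting that $0.725\cdot0.55<0.4$. The sum of the absolute differences over $n,d,b_0$ has expectation $O(e^{-\delta T}H)$. So it is $O(e^{-\delta T}L)$ for almost all $m$. By Lemma \ref{lem:tails}(iii), on summing \eqref{eq:model} over $n$ we may replace $\psi$ by its mean $1$, and multiply $b_0$ by any unit. Hence the following hold for each $f$ and almost all $m$.
\begin{enumerate}
\item[(a)] The total weight of the representations is $(\lambda_f+o(1))L$. Each single $d$ carries weight $O(e^{-\delta T}L)$.
\item[(b)] Apart from weight $o(L)$, the divisor $d$ is distributed proportionally to $1/\log d$, and the distribution of $\beta\bmod q$ is invariant under multiplication by units.
\item[(c)] The representations with $p_1n\notin\Nf$, where $p_1=cd+\nu$, have weight $o(L)$.
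\end{enumerate}
Only (c) needs more explanation. Those with $u(p_1)\ge\Theta_1(n)+T^{0.95}$ have expected weight $O(e^{-\delta S})$, by Lemma \ref{lem:collide}(ii). For the others use \eqref{eq:model}. By Lemma \ref{lem:tails}(ii) and (iv), we may assume that $\log A=\Theta_1(0.4T,n)+O(T^{0.94})$. Since $\Theta_2(n)\le T-T^{0.96}$, \eqref{eq:theta} gives
\[ a_1(u(p_1)-0.4T)\le\log(L/A)-T^{0.96}/2, \]
and \eqref{eq:far} applies.

Delete the representations in (c); they do not arise from selected preimages. For each $f$, the remaining ones have distinct multipliers, because $m/\beta=f(p_1n)$. Choose $t$ uniformly among the $Y$-rough integers in $(x/(mL),x/m]$, whose number is asymptotic to $x\PP(m)$. Let $R_f$ be the number of multipliers for which $t\beta+\nu$ is prime. If $R_f>0$, then $mt$ is a value of $f$. Conversely, all but $o(xH/L)$ of the common values that we have retained satisfy $R_\phi R_\sigma>0$. By Bonferroni's inequalities, it now suffices to prove that for fixed $i,j$,
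\begin{equation}\label{eq:moments}
\E_t\bigg[\binom{R_\phi}{i}\binom{R_\sigma}{j}\bigg]-\frac{\lambda_\phi^i\lambda_\sigma^j}{i!\,j!}\to0\quad\text{in $\QQ$-measure}.
\end{equation}
The lemma then follows on letting $\eps\to0$.

\emph{The moments.} We may assume that $\lambda_\phi$ and $\lambda_\sigma$ are bounded, and that (a)--(c) hold. Put $k=i+j$, and consider $k$-tuples consisting of $i$ representations for $\phi$ and $j$ for $\sigma$. Give each tuple the mass $L^{-k}\Sg(b_1)\cdots\Sg(b_k)$, and integrate against $\QQ$. By (a), \eqref{eq:sieve}, and \eqref{eq:ss}, we may ignore tuples in which two of the $d$'s coincide.

By \eqref{eq:pairs} and its supplement, the ratio $\Sg(\beta_1,\dots,\beta_k)/\prod\Sg(\beta_l)$ is bounded in mean square. For the same reason, the part of its Euler product over $\ell\nmid q$ is close to $1$ in measure when $q$ is a large primorial. By (b), the part over $\ell\mid q$ has mean $1+o(1)$. Thus
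\[ L^{-k}\sum\Sg(\beta_1,\dots,\beta_k)=\lambda_\phi^i\lambda_\sigma^j+o(1) \]
for almost all $m$. The mean square bound and \eqref{eq:sieve} also allow us to discard, in \eqref{eq:moments}, any set of tuples of small mass.

Take $C_1$ large in terms of $k$ in Lemma \ref{lem:bilinear}. By Markov's inequality and \eqref{eq:pairs}, we may discard the representations for which the $L^{C_2}$-smooth part of $b$ exceeds $L^{C_3}$, with an error that tends to $0$ as $C_3\to\infty$. We may also assume that $\ell^2\nmid m$ for $\ell>L^{C_2}$. Choose $\gg_KT$ disjoint bands with $L^{0.41}\le\log Q\le L^{0.42}$. The $r$ that meet fewer than $\sqrt T$ of these bands in a block contribute $O(e^{-\delta T})$ to $\E B$, with $\delta=\delta(K)$, so they may be discarded. By (b), the primes in these bands are assigned to $d$ asymptotically independently, each with probability $1/2$. So, apart from tuples of mass $o(1)$, each $\beta_l$ has a \emph{private block}. By this we mean a block that is the whole part of $m$ in its band, divides $\beta_l$, and is coprime to the other multipliers.

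For the remaining tuples we claim that
\begin{equation}\label{eq:HL}
\sum_m\sum_{\beta_1,\dots,\beta_k}\Big|\sum_t\prod_l\Lambda(t\beta_l+\nu_l)-\sum_t\prod_l\Lambda_w(t\beta_l+\nu_l)\Big|\ll xL^{O(k)-C_1}.
\end{equation}
Replace the factors one at a time, say the first, and write the absolute values as signs. Let $\bl$ be a private block of $\beta_1$, in a fixed band. Fix $m/\bl$, $\beta_1/\bl$, and $\beta_2,\dots,\beta_k$. The sign then depends only on $\bl$, and the other factors depend only on $t$. Separate the bounds on $t\bl$ by Perron's formula, and divide into dyadic ranges with $t\beta_1\asymp X$.

Write $\beta_1=\bl d_0e$, where $d_0$ is the $L^{C_2}$-smooth part. Since $t$ is $Y$-rough, $e=e(td_0e)$ in the notation of Lemma \ref{lem:bilinear}. That lemma therefore gives, for each $d_0$,
\[ \sum_e\ \sup_{|F|,|\gamma|\le1}\Big|\sum_{t,\bl}F(t)\gamma(\bl)(\Lambda-\Lambda_w)(t\bl d_0e+\nu_1)\Big|\ll\frac{X}{d_0L^{C_1}}. \]
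There are $O(x/X)$ choices for $m/\beta_1$, and at most $L^{7k}$ choices for the other multipliers. This proves \eqref{eq:HL}.

By the fundamental lemma, the second sum over $t$ in \eqref{eq:HL} is asymptotic to $x\PP(m)\Sg(\beta_1,\dots,\beta_k)$. Also $\log(t\beta_l+\nu_l)\sim L$, and proper prime powers are negligible. This gives \eqref{eq:moments}. \qed

\section{Proof of Lemma \ref{lem:bilinear}}\label{sec:bilinear}

Apart from the symbols in the statement, the notation of this section is independent of \S2. We write $b$ and $B$ for $\bl$ and $Z$. Each block is $b=cp$, with $p$ its largest prime, so that $c\le Q^{2K}\le B^{0.02}$. The letter $C$ denotes an arbitrarily large constant. Exponents $O(1)$ of $L$ are absolute. We shall choose constants in the order $C_4,C_2,C_5,K$, each large in terms of $C_1$ and the earlier ones; $C_5$ and $K$ also depend on $C_3$. Note that $Q$ exceeds every fixed power of $L$.

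\subsection{Reduction to two kernels}
Put $W=\exp(L^{0.45})$, so that $W>2B$. In this section ``rough'' means $W$-rough. We have
\begin{equation}\label{eq:mu}
\sum_{m\in I,\ m\text{ rough}}\mu(m)\chi(m)m^{-1-i\tau}\ll L^{-C}
\end{equation}
for intervals $I\subset(M,2M]$ with $X^{1/5}\le M\ll X$, for $|\tau|\le X^2$, and for characters of modulus at most $L^C$. Without the roughness condition, this follows from the Vinogradov--Korobov zero-free region and Siegel's theorem. To insert the condition, convolve $\mu$ with the indicator of the $W$-smooth numbers; smooth factors above $M^{1/2}$ are negligible.

Apply Vaughan's identity with both parameters $X^{1/5}$, restricted to rough integers. The Type I part is $I(n)=\one_{n\text{ rough}}\sum_{k\mid n}\varrho_k(n)$, where $k\le X^{2/5}$ is rough and $\varrho_k(n)\ll L$ is linear in $\log n$. Sum the identity over dyadic intervals, using \eqref{eq:mu} and the prime number theorem. This shows that $\Pi(W)\sum_k\varrho_k(n)/k=1+O(L^{-C})$ for $n\asymp X$.

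The $t$ with $e(t)>X^{1/100}$ are negligible. Fix a smaller value $e$, and blocks $b\ne b'$. Consider the four sums obtained by expanding
\[ \sum_{t\sim X/B,\ de\mid t}(I-\Lambda_w)(tb+\nu)\,(I-\Lambda_w)(tb'+\nu). \]
Each can be evaluated by the fundamental lemma. The divisors $k,k'$ must be coprime, and dropping this condition from the main term costs $L^{O(1)}/W$. The normalized local factors at primes in $(w,W]$ have product $1+O(L/w)$. So the four main terms agree, and the displayed sum is $O(L^{-C}X/(Bde))$. By Cauchy's inequality in $t$ and summation over $e$, the contribution of $I-\Lambda_w$ is acceptable.

The Type II part is a sum of $O(L)$ convolutions $\mathcal A=\alpha*\beta$. Here $\alpha$ is $\mu$ restricted to the rough $m\sim M$, and $\beta\ll L$ is supported on the rough $n\sim N$, with $M,N\ge X^{1/5}$ and $MN\asymp X$. Apply Cauchy's inequality in $t$. Only $O(B^2/Q)$ pairs of blocks have a common factor, so it suffices to show that
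\begin{equation}\label{eq:square}
\sum_{(b,b')=1}\ \sum_{d\mid t}\Gamma(e(t))\mathcal A(tb+\nu)\mathcal A(tb'+\nu)\ll\frac{XB}{dL^{2C_1+2}},\qquad \Gamma(e)=\gamma(b,e)\overline{\gamma(b',e)}.
\end{equation}

Divide the primes that can occur in $e(t)$ into $O(L^{C_4+1})$ sets $\mathcal P_j$, each with reciprocal sum at most $L^{-C_4}$. Let $\mathbf l_j$ be independent random variables, equal to $\ell\in\mathcal P_j$ with probability $1/\ell$, and otherwise equal to $1$. Let $\Gamma_j(t)$ be the expected value of $\Gamma(e(t))$ after the part of $e(t)$ in $\mathcal P_i$ is replaced by $\mathbf l_i$ for each $i>j$. If $t$ has at most one prime factor in $\mathcal P_j$, then
\[ \Gamma_j(t)-\Gamma_{j-1}(t)=2\sum_{\ell\in\mathcal P_j}\gamma_\ell\,(\one_{\ell\mid t}-1/\ell). \]
Here $|\gamma_\ell|\le1$, and $\gamma_\ell$ depends only on $b$, $b'$, and the primes of the earlier sets that divide $t$. Among the multiples of $d$, the $t$ having two prime factors in one set form a proportion $O(L^{1-C_4})$. By Cauchy's inequality and standard divisor bounds in progressions, they cause an error $O(XBL^{O(1)-C_4/2}/d)$.

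For the term $\Gamma_0$, fix the $\mathbf l_j$ and detect $d\mid t$ by characters modulo $d$. These twist $\alpha$ and $\beta$. Now write $tb+\nu=mn$ and $tb'+\nu=m'n'$. Since $(b,b')=1$, such a $t$ exists exactly when
\[ k:=b'mn-bm'n'=\nu(b'-b). \]
Fix a smooth $\Psi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\mathfrak M$ be the set of $\theta\bmod1$ within $2L^{C_5}/B$ of a fraction with denominator at most $L^{C_5}$. It has measure $O(L^{3C_5}/B)$; call its complement $\mathfrak m$. We have to estimate
\[ \Sigma(\kappa)=\sum_{(b,b')=1}\ \sum_{m,n,m',n'}\alpha_m\beta_n\alpha'_{m'}\beta'_{n'}\,\kappa, \]
where $\alpha',\beta'$ are of the same type as $\alpha,\beta$, for the two kernels
\begin{align*}
\kappa_1&=\one_{k=\nu(b'-b)}\one_{d\mid t}\sum_{\ell\in\mathcal P_j}\gamma_\ell\,(\one_{\ell\mid t}-1/\ell),\\
\kappa_2&=\gamma(b)\gamma'(b')\Psi(k/B)\int_{\mathfrak m}e^{2\pi i\theta(k-\nu(b'-b))}\,d\theta\qquad(|\gamma|,|\gamma'|\le1),
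\end{align*}
and for the analogue of $\kappa_2$ over $\mathfrak M$. We show that the last of these gives $O(XBL^{-C})$, and that
\begin{equation}\label{eq:goal}
\Sigma(\kappa_i)\ll XBL^3\big(\eps_i+L^{1+2C_5}J^{-K/2}\big),
\end{equation}
where $\eps_1=L^{(1-C_2)/2}/d$, $\eps_2=L^{1-C_5}$, and $J=\lfloor L^{0.005}\rfloor$. With our order of choosing constants, these bounds prove \eqref{eq:square}.

\subsection{The major arcs}
This is a simple case of the method of Matom\"aki and Radziwi\l\l{} \cite{MR}. Fix $\theta\in\mathfrak M$. Split the variables into classes modulo the denominator of the nearby fraction, using characters for $mn$ and $m'n'$. We obtain $L^{O(C_5)}$ sums
\[ \sum_{l,l'\asymp XB}v(l)v'(l')\Psi_1((l-l')/B),\qquad v=\gamma'*\alpha*\beta,\quad v'=\gamma*\alpha'*\beta', \]
where $\Psi_1$ is bounded, is supported in $[-2,2]$, and has derivative $O(L^{C_5})$. We must save an arbitrary power of $L$ on $XB^2$. Average over translations of $l$ by at most $h=BL^{-C'}$, with $C'$ large. It is then enough to save an arbitrary power of $L$ in the mean square of the averages of $v$ over intervals of length $h$. By Parseval's identity (see \cite[Lemma 14]{MR}), this mean square is
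\[ \ll\sup_{T_1\ge XB/h}\frac{XB}{hT_1}\int_{-T_1}^{T_1}|\widehat{\gamma'}(\tau)\widehat\alpha(\tau)\widehat\beta(\tau)|^2\,d\tau,\qquad \widehat\alpha(\tau)=\sum\alpha_mm^{-1-i\tau}. \]
The mean value theorem for the whole product disposes of $T_1>XB$. The mean value theorem for $\widehat\alpha\widehat\beta$ disposes of the $\tau$ with $|\widehat{\gamma'}(\tau)|\le L^{-C''}$, where $C''$ is large in terms of $C'$.

Let $\mathcal R$ be a $1$-spaced set of the other $\tau$. Raise $\widehat{\gamma'}$ to the power $j=\lceil\log(XB)/\log B\rceil\ll L^{0.9}$. The coefficients are at most $((K+1)j)!$, so the discrete mean value theorem gives $|\mathcal R|\le\exp(O(j\log L))=X^{o(1)}$. By van der Corput's estimates, $\sum_{n\sim N}n^{i\tau}\ll N/(1+|\tau|)+N^{1-\delta}$ for $|\tau|\le X^2$. The Hal\'asz--Montgomery inequality therefore gives $\sum_{\tau\in\mathcal R}|\widehat\beta(\tau)|^2\ll L^{O(1)}$. Now \eqref{eq:mu} supplies the saving.

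\subsection{The graph}
A \emph{pad} is an integer $D\sim D_0$ that is a product of $J-K$ distinct primes of $(Q,Q^2]$. Let $V$ be the reciprocal sum of the primes in this interval. By the pigeonhole principle, we can choose $D_0$ so that the number of pads is
\[ N_0\gg D_0L^{-1}V^{J-K}/(J-K)!. \]
Put $H=D_0B$. A \emph{label} is a product $s=Db$ of a pad and a block $b\sim B$ coprime to it. A \emph{site} is a pair $(P,s)$, where $s$ is a label and $P=(P_1,P_2)\in\Z^2$ is primitive, with $HM<P_1\le8HM$. The site is \emph{present} if $s\mid P_1$.

Take a left and a right copy of the sites. Join a left site $(P,Db')$ to a right site $(P',Db)$ if $(b,b')=1$ and $\det(P,P')=Dk$ for an integer $|k|\le2B$. Call the edge \emph{exact} if $k=\nu(b'-b)$. Give it the weight $\kappa=\kappa_1$ or $\kappa_2$. In $\kappa_1$, a condition $l\mid t$ is to be read as
\begin{equation}\label{eq:t}
P_1P_2'\equiv\nu Db'\pmod l,\qquad\text{or equivalently}\qquad P_1'P_2\equiv\nu Db\pmod l.
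\end{equation}
Then $|\kappa|\ll\bar\kappa:=(\one_{\rm exact}+L^{3C_5}/B)\mathcal N$, where $\mathcal N=1+\one_{\rm exact}\sum_{\ell\in\mathcal P_j}\one_{\ell\mid t}$ for $\kappa_1$, and $\mathcal N=1$ for $\kappa_2$.

On the present sites, define a left vector $\alpha_{P_1/s}\beta'_{P_2}$ and a right vector $\alpha'_{P_1/s}\beta_{P_2}$. A term of $\Sigma(\kappa)$ and a pad $D$ coprime to $bb'$ give an edge
\[ P=(Db'm,n'),\qquad P'=(Dbm',n). \]
These vectors are primitive, because $m,n,m',n'$ are rough and $0<|k|<W$. All but a proportion $O(LJ/Q)$ of the pads are coprime to $bb'$. So, with a negligible error, $N_0\Sigma(\kappa)$ is the bilinear form of the graph evaluated at our two vectors.

Both vectors are $O(L)$. They are supported on the set $\Omega$ of primitive $P\in(HM,8HM]\times(N,2N]$. The number of present sites with $P\in\Omega$ is $O(\mathcal M)$, where
\begin{equation}\label{eq:M}
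\mathcal M:=|\Omega|\sum_s1/s\ll HXV^J/J!\ll N_0XBLJ^{-K}.
\end{equation}

Complete $P$ to a basis $(P,P^*)$ of determinant $1$, and put $\xi=P_1^*/P_1\bmod1$. The neighbors of $(P,s)$ that use the pad $D$ have vectors
\begin{equation}\label{eq:box}
P'=lP+kDP^*,\qquad |k|\le2B,\qquad |l+kD\xi|\le8.
\end{equation}
Call $(P,s)$ \emph{good} if $n\xi$ is at distance more than $B^{-0.6}$ from $\Z$ for all nonzero $n$ of the following two forms: $n=kD$ with $1\le k\le B^{0.4}$, and $n=Dc-D'c'$ with $1\le c,c'\le B^{0.02}$. Here $D$ and $D'$ run over the pads dividing $s$, of which there are at most $J^K$. For each label, the bad $\xi$ have measure $O(B^{-0.1})$. A good site has two properties.
\begin{enumerate}
\item[(G1)] The lattice $\{lP+kDP^*\}$ has a basis in which any fixed dilate of \eqref{eq:box} lies in a box with sides $K_1,K_2\gg B^{0.4}$ and $K_1K_2\asymp B$.
\item[(G2)] Given $p$ and a line through the origin modulo $p$, at most one exact edge leads to a site $(P',Dcp)$ with $P'$ on this line.
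\end{enumerate}
For (G1), the first minimum of the lattice with respect to \eqref{eq:box} is $\gg B^{-0.6}$, and the product of the two minima is $\asymp1/B$. For (G2), an exact edge has $P'=lP+\nu(s-Dcp)P^*$, and $p\nmid s$. Two such vectors on one line have $l\equiv l'\pmod p$. Subtracting the inequalities \eqref{eq:box} and dividing by $p$, we find that $(Dc-D'c')\xi$ is within $16/p<B^{-0.6}$ of an integer. Hence $Dc=D'c'$, and then $l=l'$.

Let $\mathcal T$ be the Hermitian weighted adjacency operator on the good present sites, and put $R=\lceil L^{0.425}\rceil$. Comparing slopes $P_2/P_1$, we see that $O(RH^2)=e^{O(R)}$ sites lie within $R$ steps of a given one. For either of our vectors $\mathbf a$, H\"older's and Cauchy's inequalities give
\begin{equation}\label{eq:power}
\|\mathcal T\mathbf a\|\le\|\mathbf a\|^{1-1/R}\|\mathcal T^R\mathbf a\|^{1/R},\qquad \|\mathcal T^R\mathbf a\|^2\le e^{O(R)}\sum_{v}\|\mathcal T^R\one_v\|^2,
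\end{equation}
where $v$ runs over the good present sites with $P\in\Omega$.

\subsection{Passage to a random model}
For $P\in\Omega$, let $g=(g_{ij})\in SL_2(\Z)$ have first column $P$ and $\xi=g_{12}/g_{11}\in[0,1)$. We claim that for $q\le X^{o(1)}$, the triple $(g_{11}/HM,\xi,g\bmod q)$ is equidistributed in $(1,8]\times[0,1)\times SL_2(\Z/q\Z)$, with error $O(X^{-\delta})$ for the probability of each box.

Fix $g_0\in SL_2(\Z/q\Z)$. By M\"obius inversion, $P$ is equidistributed among the primitive classes modulo $q$. If $P$ is congruent to the first column of $g_0$, then its completions congruent to $g_0$ determine $\xi$ modulo $q$. By the Erd\H{o}s--Tur\'an inequality, we need a power saving in $\sum e^{2\pi ih\xi/q}$ for $0<|h|\le X^{1/100}$. Suppose that $HM\le N$. Fix $g_{11}$, and write $qg_{11}=q_1q_2$ with $q_1\mid q^\infty$ and $(q_2,q)=1$. We may discard the $g_{11}$ with $q_1>X^{1/100}$. As $g_{21}$ runs over a class modulo $q_1$, the entry $g_{12}$ is constant modulo $q_1$ and congruent to $-g_{21}^{-1}$ modulo $q_2$. Weil's bound for incomplete Kloosterman sums gives the saving. If $HM>N$, exchange the rows, using $g_{22}/g_{21}=\xi+1/(g_{11}g_{21})$. This proves the claim.

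Write the sites near $P$ as $(gz,s)$ with $z\in\Z^2$. In terms of $z$, the sites, the edges, and goodness depend only on the real parameters $g_{11}/HM$ and $\xi$. A site is present when $z\in\omega_\ell$ for all $\ell\mid s$, where $\omega_\ell$ is the line annihilated by the first row of $g$ modulo $\ell$. In the \emph{model}, the real parameters and the reductions of $g$ to coprime moduli are uniform and independent. Then the $\omega_\ell$ are independent uniform lines, and a site is present with probability $\pi(s)=\prod_{\ell\mid s}(\ell+1)^{-1}$. A direct count in $SL_2(\Z/\ell\Z)$ shows that on an exact edge, for $\ell\in\bigcup\mathcal P_i$, the condition \eqref{eq:t} has probability $1/\ell+O(1/\ell^2)$.

Put $\Delta=J^KL^{3C_5}$ and $\Xi=\eps_iJ^K+L\Delta^{1/2}$. In the next subsection we prove that in the model,
\begin{equation}\label{eq:modelmoment}
\E\|\mathcal T^R\one_{(P,s)}\|^2\le\pi(s)\,O(\Xi)^{2R}.
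\end{equation}
We also prove the bound $\pi(s)L^{O_K(R)}$ for the same quantity with $\bar\kappa$ in place of $\kappa$.

To transfer \eqref{eq:modelmoment}, expand the last sum in \eqref{eq:power} into closed walks of length $2R$. For $\kappa_1$, also choose a prime $\ell\in\mathcal P_j$ on each edge. In the coordinates $z$ there are $X^{o(1)}$ such walks, since $R\log(BY)\ll L^{0.975}$. Each restricts the real parameters to a region bounded by $X^{o(1)}$ monotone curves. Apart from the factors $\gamma_\ell$, its weight depends on $g$ to a modulus $X^{o(1)}$.

The product of the $\gamma_\ell$ depends on which primes of the earlier sets divide the $2R$ numbers $t$. Let $n$ be the number of those primes that divide at least one of them. Expand the product by inclusion--exclusion over sets of these primes, and keep the sets with at most $r=\lceil L^{0.44}\rceil$ elements. The error is at most $2\cdot3^r\binom nr$. Both the truncation and this majorant are sums of $X^{o(1)}$ functions of $g$ to moduli at most $Y^r=X^{o(1)}$. In the model, $\E\binom nr\le O(R\log L)^r/r!\le L^{-0.01r}$, which overwhelms $L^{O_K(R)}$.

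Hence the last sum in \eqref{eq:power} is at most $\mathcal M\,O(\Xi)^{2R}$. By the same comparison for single edges, the edges at bad present sites with $P\in\Omega$ have total absolute weight $O(\mathcal M\Delta B^{-0.1})$. So our bilinear form is $O(L^2\mathcal M\Xi)$, and \eqref{eq:goal} follows from \eqref{eq:M}.

\subsection{Vectors of low degree}
It remains to prove \eqref{eq:modelmoment}. Condition on the real parameters, on $g\bmod d$, and on $g$ modulo the primes of the earlier sets. The remaining independent variables are the $\omega_\ell$ for $\ell$ in the band and, for $\kappa_1$, the $g\bmod\ell$ for $\ell\in\mathcal P_j$. Let $\E_\ell$ denote averaging over the variable at $\ell$. Put $\DD_\ell=1-\E_\ell$ and $\E_b=\prod_{\ell\mid b}\E_\ell$. Say that a function $F$ has \emph{low degree} if it is a sum of functions each depending on at most $(K+2)R$ of the variables. The Efron--Stein decomposition \cite{ES} then gives
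\begin{equation}\label{eq:ES}
\sum_\ell\E|\DD_\ell F|^2\ll R\,\E|F|^2.
\end{equation}

If a site $v$ with label $s$ is present, then $\omega_\ell$ is determined for all $\ell\mid s$. So a random vector on the present sites is a family $\mathbf F=(F_v)$, in which $F_v$ does not depend on these lines. Its expected squared norm is $\|\mathbf F\|^2=\sum_v\pi(s)\E|F_v|^2$. For $i\le R$, the entries of $\mathcal T^i\one_{(P,s)}$ have low degree, because each step brings in at most $K+2$ variables. It therefore suffices to prove that
\begin{equation}\label{eq:lowdeg}
|\E\langle\mathcal T\mathbf F',\mathbf F\rangle|\ll\Xi\,\|\mathbf F\|\,\|\mathbf F'\|
\end{equation}
whenever all entries of $\mathbf F$ and $\mathbf F'$ have low degree.

Fix a good site and a function $F$ of low degree. For an edge at this site, let $b=cp$ be the block at the other end. Let $I$ be the indicator that the other end lies on $\omega_\ell$ for all $\ell\mid b$. We claim that, summing over the edges at the site,
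\begin{equation}\label{eq:influence}
\sum\E\big[I\bar\kappa\,|\E_bF|^2\big]\ll R\Delta\,\E|F|^2,\qquad \sum\E\big[I\bar\kappa\,|F-\E_bF|^2\big]\ll R^2\,\E|F|^2.
\end{equation}
For any $G$ of low degree, $\E[\one_{\ell\mid t}|G|^2]\ll\E|G|^2/\ell+\E|\DD_\ell G|^2$. This also holds with all lines fixed. So by \eqref{eq:ES}, we may delete the factor $\mathcal N$ from $\bar\kappa$ at the cost of a factor $O(R)$. For each pad and each $b$, there are $O(1)$ exact edges and $O(B)$ edges in all, and $\E I\le1/b$. This gives the first bound.

For the second, write $F-\E_bF$ as a telescoping sum of $K+1$ terms $\E_{b_\ell}\DD_\ell F$, one for each $\ell\mid b$. Here $b_\ell$ is the product of the prime factors of $b$ that exceed $\ell$. By Jensen's inequality,
\[ \E\big[I\,|\E_{b_\ell}\DD_\ell F|^2\big]\le\E\big[(\E_{b_\ell}I)\,|\DD_\ell F|^2\big]. \]
In view of \eqref{eq:ES}, it suffices to show that for each $\ell$ and every configuration of lines,
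\begin{equation}\label{eq:mult}
\sum_{\text{edges with }\ell\mid b}(\one_{\rm exact}+L^{3C_5}/B)\,\E_{b_\ell}I\ll1.
\end{equation}

Suppose that $\ell=p$. The exact edges contribute at most $1$, by (G2). By (G1), for each pad and each $c$ there are $O(B^{0.6})$ vectors \eqref{eq:box} on $\omega_p$. So the rest of the sum is $O(\Delta B^{-0.38})$.

Suppose next that $\ell\mid c$. The condition at $p$ has then been averaged, giving a factor $O(c/B)$. Fix the pad, $c$, and the lines at the primes dividing $c$. On an exact edge, $k$ is a prescribed unit modulo $c$, so the lines determine the vector \eqref{eq:box} modulo $c$. By (G1) there are $O(B/c^2)$ such vectors, and each determines $p$. For general edges there are $O(B/c)$ vectors and $O(B/c)$ primes $p$. The contribution is therefore $O(L^{3C_5}/c)$. Summing over pads and over $c\equiv0\pmod\ell$ gives $O(\Delta/Q)$. This proves \eqref{eq:mult}, and hence \eqref{eq:influence}.

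By Cauchy's inequality, \eqref{eq:influence} already gives the bound claimed after \eqref{eq:modelmoment} for $\bar\kappa$. It also allows us, on each edge from $v=(P,Db')$ to $v'=(P',Db)$ in \eqref{eq:lowdeg}, to replace $F_v$ by $\E_bF_v$ and $F'_{v'}$ by $\E_{b'}F'_{v'}$. The total error is $O(L\Delta^{1/2}\|\mathbf F\|\|\mathbf F'\|)$. The new functions, and $\kappa$, are independent of the event that both sites are present, which has probability $\pi(Dbb')$. Moreover, $F_v$ does not depend on the lines at $b'$, nor $F'_{v'}$ on those at $b$. So the resulting form is exactly
\begin{equation}\label{eq:ideal}
\sum_{\rm edges}\pi(Dbb')\,\E\big[\kappa\,\overline{F_v}F'_{v'}\big].
\end{equation}
We must show that this is $O(\eps_iJ^K\|\mathbf F\|\|\mathbf F'\|)$.

\emph{The kernel $\kappa_1$.} Fix a good site, a pad, and $c$. Exactness prescribes $k$ modulo $c$, and \eqref{eq:t} confines the other vector to an affine line modulo $l$. So by (G1), the sum of $\pi(b)$ over the exact edges at the site with $d\mid t$ is $O(J^K/d)$. If we also require $\ell\mid t$, the bound gains a factor $O(1/\ell+B^{-0.3})=O(L^{-C_2})$, whatever $g\bmod\ell$ may be.

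In the term of \eqref{eq:ideal} belonging to $\ell$, split both functions by $1=\E_\ell+\DD_\ell$. Since $\E(\one_{\ell\mid t}-1/\ell)\ll\ell^{-2}$, the terms with two $\E_\ell$'s contribute $O(L^{-C_2}J^Kd^{-1}\|\mathbf F\|\|\mathbf F'\|)$. For the other terms, use Cauchy's inequality with the weights $\pi(b)\one_{d\mid t}(\one_{\ell\mid t}+1/\ell)$. Summed over $\ell$ and over the exact edges at $v$, the weighted mean of $|\E_\ell F_v|^2$ is $O(J^Kd^{-1}\E|F_v|^2)$. By \eqref{eq:ES}, that of $|\DD_\ell F_v|^2$ is $O(RL^{-C_2}J^Kd^{-1}\E|F_v|^2)$. As $R\le L$, this gives the bound with $\eps_1$.

\emph{The kernel $\kappa_2$.} Here we may fix all the random variables. Each label contains at most $J^K$ pads, so it suffices to bound by $O(\eps_2)$ the norm of the form belonging to one pad $D$. By Schur's test, dropping the condition $(b,b')=1$ changes this norm by $O(L^{3C_5}/Q)$. Sort the vectors $P$ by the lines they span modulo the primes dividing $D$, and by intervals of length $4H/(HM)^2$ for their slopes. Only vectors with the same lines, in equal or adjacent intervals, interact. By (G1), two such groups of good sites lie in one box of sides $K_1,K_2$. In its coordinates, $k=\pm(z_1z_2'-z_2z_1')$.

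Write $\Psi(k/B)=\int\widehat\Psi(u)e^{2\pi iuk/B}\,du$; the range $|u|>L^{C_5}$ is negligible. For the other $u$ and for $\theta\in\mathfrak m$, Dirichlet's theorem gives a reduced fraction within $q^{-2}$ of $\theta'=\theta+u/B$, with denominator $L^{C_5}<q\le B/L^{C_5}$. The matrix $(e^{2\pi i\theta'k})_{z,z'}$ is a tensor product of two matrices of the form $(e^{\pm2\pi i\theta'z_1z_2'})$. By Vinogradov's bilinear estimate, its norm is
\[ \ll BL\,(1/q+B^{-0.4}+q/B)\ll BL^{1-C_5}. \]
The sums over $b$ and $b'$ have now separated. By Parseval's identity,
\[ \int_0^1\Big|\sum_b\pi(b)\gamma(b)F'_{(P',Db)}e^{2\pi i\nu\theta b}\Big|^2d\theta\le\frac1B\sum_b\pi(b)|F'_{(P',Db)}|^2, \]
and similarly on the left. Cauchy's inequality in $\theta$ gives the norm $O(L^{1-C_5})=O(\eps_2)$. This proves \eqref{eq:lowdeg}, and with it Lemma \ref{lem:bilinear}. \qed

\medskip
{\bf Remarks.} Theorem \ref{thm:main} does not assert that $V_\sigma(x)/V_\phi(x)$ has a limit; the statement about the order of magnitude needs only \eqref{eq:ford}. The proof is ineffective, because it uses Siegel's theorem.

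\end{document}
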